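\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\baselineskip=15.2pt

\title{Holonomy and asphericity of compact affine manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57N16, 53C05, 53C50}

\keywords{Affine manifold, discompactness, Markus conjecture, aspherical manifold, flat symplectic manifold}


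\begin{abstract}
Let $M$ be a compact connected affine manifold whose linear holonomy has
discompactness at most $d$, where $d \geq 1$. We show that the homology of the
universal cover of $M$ vanishes in all degrees at least $d$. In particular, compact
flat symplectic four--manifolds and compact flat pseudo--Riemannian manifolds of
signature $(p,2)$ are aspherical, and such a manifold is complete if and only if its
fundamental group is virtually solvable. To prove this, we combine Morse theory on the
universal cover with a maximum principle for the intersection numbers of a cycle with
flat discs.
\end{abstract}

\maketitle

\section{Introduction}

A flat torsion--free connection $D$ on the tangent bundle of a smooth manifold $M$ of
dimension $n$ is called an affine structure on $M$. It determines a local
diffeomorphism from the universal cover of $M$ to $\RR^n$, the developing map, which is
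equivariant for a holonomy representation of $\pi_1(M)$ by affine transformations. The
structure is {\em complete\/} if the developing map is a diffeomorphism, and it is
{\em special\/} if there is a parallel volume form.

Hermitian--Einstein metrics and vortices on compact special affine manifolds were
constructed in \cite{Lo09}, \cite{BL11} and \cite{BLS13}. One purpose of that theory,
stated in \cite{BL11}, is to help determine which compact manifolds carry such
structures. Following a suggestion of Goldman, the flat symplectic four--manifolds,
meaning the affine four--manifolds with a parallel symplectic form, are proposed there
as a first class to be understood.

The difficulty is that a compact affine manifold need not be complete. Markus
conjectured that a compact special affine manifold is complete. Its universal cover
would then be diffeomorphic to $\RR^n$, and this topological assertion is part of what
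is known as the weak Markus conjecture. Carri\`ere \cite{Ca89} approached these
questions through the {\em discompactness\/} of the linear holonomy, which is the
largest number of directions that a sequence of holonomy elements can contract to zero
(see Definition \ref{def-disc}). It is at most
\begin{itemize}
\item $n-1$ for a special affine manifold,

\item $n/2$ for a flat symplectic manifold, and

\item $\min(p,p')$ for a flat pseudo--Riemannian manifold of signature $(p,p')$.
\end{itemize}
Carri\`ere proved that the universal cover is convex if the discompactness is at most
one, and he deduced that compact flat Lorentz manifolds are complete. Choi \cite{Ch00}
proved that the universal cover is diffeomorphic to $\RR^3$ if $n=3$ and the
discompactness is at most two. In signature $(2,2)$, Diaf, Galiay and Hanounah
\cite{DGH26} have recently proved completeness under the assumption that $M$ is a
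quotient of a domain in $\RR^4$. Without such an assumption, we know of no earlier
result showing that compact flat symplectic four--manifolds, or compact flat manifolds
of signature $(2,2)$, are aspherical.

The purpose of this paper is to find the topological counterpart of Carri\`ere's
theorem for every dimension and every value of the discompactness, with no assumption
on the developing map or on the fundamental group. The result is as follows (see
Theorem \ref{main}).

\begin{theorem}\label{intro-main}
Let $M$ be a compact connected affine manifold whose linear holonomy has
discompactness at most $d$, where $d \geq 1$. Let $X$ be the universal cover of $M$, or
any connected cover on which the developing map is defined. Then
\[
H_i(X;A) \,=\, 0
\]
for all $i \geq d$ and all abelian groups $A$.
\end{theorem}

The bound is optimal for every $d \geq 2$. Indeed, the product of the Hopf manifold
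$(\RR^d \setminus \{0\})/(x \sim 2x)$ with a flat torus has discompactness $d$, and its
holonomy cover is homotopy equivalent to $S^{d-1}$.

The case $d=2$ includes the class proposed by Goldman and the first pseudo--Riemannian
signatures beyond the Lorentzian one (see Corollaries \ref{aspherical} and
\ref{complete}).

\begin{theorem}\label{intro-two}
Let $M$ be a compact connected flat symplectic four--manifold, or a compact connected
flat pseudo--Riemannian manifold of signature $(p,2)$ with $p \geq 2$. Then the
following hold.
\begin{enumerate}
\item[(i)] $M$ is aspherical. If $n = \dim M \geq 5$, its universal cover is
diffeomorphic to $\RR^n$.

\item[(ii)] $M$ is complete if and only if $\pi_1(M)$ is virtually solvable.
\end{enumerate}
\end{theorem}

The case $d=n-1$ shows that the fundamental group of a compact special affine manifold
of dimension at least three has one end. Also, compact flat symplectic manifolds and
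compact flat pseudo--Riemannian manifolds of dimension at least three are prime up to
homotopy spheres (see Corollary \ref{prime}). Connected sums of affine manifolds were
studied earlier in \cite{Sm81}, \cite{Wu11} and \cite{Ch14}.

We do not settle the conjecture of Markus in any of these classes. Theorem
\ref{intro-two} reduces it to a question about the fundamental group. In dimension
four we prove that the universal cover is contractible, but not that it is $\RR^4$.

The proof has two parts. We add to the square of the Euclidean norm a small multiple of
an exhaustion function with bounded Hessian, as in Oka's treatment of unramified
domains \cite{Ok53}. The sum has Morse index at most $d$, and the argument of Andreotti
and Frankel \cite{AF59} gives the vanishing in degrees greater than $d$. This says
nothing about $\pi_2(M)$ when $d=2$, so the main point is the degree $d$ itself. We
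detect each critical point of index $d$ by a flat disc of codimension $d$, and we show
by a maximum principle that these discs have intersection number zero with the cycles
in question. The idea of reading the holonomy from the shapes of small ellipsoids in
the universal cover is Carri\`ere's, and Morse theory was used in dimension three by
Choi.

\section{Preliminaries}

\subsection{Affine manifolds}\label{sec-affine}

Throughout, $(M,D)$ is a compact connected affine manifold of dimension $n$ without
boundary, and $\Gamma \subset \Aff(\RR^n)$ is its holonomy group. The {\em holonomy
cover\/} of $M$ is the cover corresponding to the kernel of the holonomy
representation; its deck group is $\Gamma$. Let $X$ be any connected cover of the
holonomy cover, and let
\[
\dev \,:\, X \,\longrightarrow\, \RR^n
\]
be the developing map. We use $\dev$ to orient $X$ and to identify every tangent space
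of $X$ with $\RR^n$. The Euclidean inner product and norm are denoted by
$\langle\ ,\ \rangle$ and $|\cdot|$. Orthogonality always refers to this inner product.
Define
\[
q \,:\, X \,\longrightarrow\, \RR \, , \qquad q(x) \,:=\, |\dev(x)|^2 \, .
\]
For a function $f$ on $X$, we write $D^2 f := D\,df$ for its Hessian in affine
coordinates. Thus $D^2 q(v,v) = 2|v|^2$.

Fix a Riemannian metric $g$ on $M$. Its pullback to $X$, also denoted by $g$, is
complete. The $g$--norm at $x \in X$ of a vector or a tensor is denoted by $|\cdot|_x$.
If the $D$--geodesic from $x$ with initial velocity $v$ exists up to time one, we
denote its endpoint by $x+v$. Then $\dev(x+v) = \dev(x)+v$.

Since $M$ is compact, there are constants $\iota > 0$ and $C \geq 1$ with the following
properties. For all $x \in X$, the point $x+v$ is defined whenever $|v|_x \leq \iota$,
and
\begin{equation}\label{compare}
|w|_{x+v}^2 \,\leq\, 2\,|w|_x^2 \qquad (|v|_x \leq \iota \, , \ w \in \RR^n) \, .
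\end{equation}
Also,
\begin{equation}\label{derivative}
|(D_v g)(w,w)| \,\leq\, C\, |v|_x\, |w|_x^2 \qquad (v,w \in T_xX) \, .
\end{equation}
The map $v \longmapsto x+v$ is an embedding of the ellipsoid $\{|v|_x \leq \iota\}$,
because its composition with $\dev$ is a translation.

\begin{lemma}\label{exhaustion}
There is a smooth proper function $u : X \longrightarrow [0,\infty)$ such that $du$ and
$D^2u$ are bounded with respect to $g$.
\end{lemma}

\begin{proof}
Take a finite partition of unity on $M$ whose members are supported in small
coordinate balls. Lift each member to the components of the preimage of its ball. This
gives a partition of unity $\{\rho_\alpha\}$ on $X$ of bounded multiplicity. The
supports have $g$--diameter at most some constant $b$, and $d\rho_\alpha$ and
$D^2\rho_\alpha$ are bounded independently of $\alpha$. Choose $y_0 \in X$ and points
$y_\alpha$ in the supports, and put
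\[
u \,:=\, \sum_\alpha \dist_g(y_0,y_\alpha)\, \rho_\alpha \, .
\]
For a fixed point $x$, we have
\[
u - \dist_g(y_0,x) \,=\, \sum_\alpha
\big(\dist_g(y_0,y_\alpha) - \dist_g(y_0,x)\big)\, \rho_\alpha \, .
\]
The coefficients of those $\rho_\alpha$ whose support contains $x$ are bounded by $b$
in absolute value. This gives the bounds on the derivatives at $x$. It also gives
$|u(x) - \dist_g(y_0,x)| \leq b$, so $u$ is proper.
\end{proof}

\subsection{Discompactness}

Let $s_1(L) \geq \cdots \geq s_n(L)$ be the singular values of $L \in \GL(n,\RR)$. They
are the semi--axes of the image of the unit ball under $L$.

\begin{definition}[\cite{Ca89}]\label{def-disc}
The {\em discompactness\/} of a subgroup $H \subset \GL(n,\RR)$ is the largest integer
$d \in \{0,\dots,n\}$ for which there is a sequence in $H$ whose $d$ smallest singular
values tend to zero. The discompactness of $M$ is that of the group of linear parts of
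$\Gamma$.
\end{definition}

So for $d<n$, the discompactness of $H$ is at most $d$ if and only if
\[
\inf_{L \in H} s_{n-d}(L) \,>\, 0 \, .
\]
This condition does not depend on the Euclidean structure. If $|\det L| = 1$, then
$s_1(L) \geq 1$. An element of $\Sp(2m,\RR)$ has at most $m$ singular values less than
one, and an element of $\mathrm{O}(p,p')$ has at most $\min(p,p')$. This proves the
three bounds listed in the introduction.

From now until the end of the proof of Theorem \ref{main}, we assume that the
discompactness of $M$ is at most $d$, with $1 \leq d \leq n-1$, and we put
\[
k \,:=\, n-d \, .
\]

\begin{lemma}\label{long}
There is a constant $c>0$ such that for every $x \in X$ there is a $k$--dimensional
subspace $P \subset \RR^n$ with
\[
|v|_x^2 \,\leq\, c\,|v|^2 \qquad \text{for all } v \in P \, .
\]
\end{lemma}

\begin{proof}
It suffices to treat the holonomy cover. Let $K$ be a compact subset of it whose
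translates under $\Gamma$ cover it. On $K$ we have $|\cdot|_y \leq C_0 |\cdot|$ for some
$C_0$. Write $x = \gamma y$ with $y \in K$ and $\gamma \in \Gamma$, and let $L$ be the
linear part of $\gamma$. Then
\[
|v|_x \,=\, |L^{-1}v|_y \,\leq\, C_0\, |L^{-1}v| \, .
\]
Let $P$ be the span of the $k$ longest axes of the image of the unit ball under $L$.
For $v \in P$ we have $|L^{-1}v| \leq |v|/s_k(L)$, and $s_k(L)$ is bounded away from
zero.
\end{proof}

\section{Intersections with flat discs}\label{sec-discs}

For $x \in X$ and a $k$--dimensional subspace $P \subset \RR^n$, define
\[
h(x,P) \,:=\, \sum_{j=1}^k |p_j|_x^2 \, ,
\]
where $p_1,\dots,p_k$ is a Euclidean orthonormal basis of $P$. This is a smooth function
of $(x,P)$, and $|v|_x^2 \leq h(x,P)\,|v|^2$ for $v \in P$.

Fix a number $R>0$, and define the constants
\begin{equation}\label{constants}
\begin{gathered}
a \,:=\, 2k(c+1) \, , \qquad \beta \,:=\, C\,(a+1)^{3/2}\sqrt{R} \, , \qquad
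\Lambda \,:=\, c+1+\beta^2 \, , \\
r \,:=\, \min\Big(1 \, , \ \frac{\iota}{\sqrt{a+1+\Lambda}}\Big) \, .
\end{gathered}
\end{equation}
If $h(x,P) \leq a+1$, we have the embedded {\em flat disc}
\[
\Delta(x,P) \,:=\, \{\, x+v \,:\, v \in P \, , \ |v| \leq r \,\} \,\subset\, X \, .
\]
We say that $(x,P)$ is {\em centered\/} if $\dev(x)$ is orthogonal to $P$. In that case
\begin{equation}\label{pythagoras}
q(x+v) \,=\, q(x) + |v|^2 \qquad (v \in P \, , \ |v| \leq r) \, .
\end{equation}

Let $A$ be an abelian group, and let $z$ be a singular $d$--cycle in $X$ with
coefficients in $A$. Its support $|z|$ is compact. If $\Delta$ is an embedded compact
$k$--disc whose boundary misses $|z|$, the intersection number $z \cdot \Delta \in A$ is
defined up to sign. It does not change when $\Delta$ is moved with its boundary staying
away from $|z|$. It vanishes if $\Delta$, together with a chain that misses $|z|$, is a
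boundary.

\begin{proposition}\label{discs}
Let $T \leq R$, and let $z$ be a $d$--cycle supported in $\{q \leq T\}$. If $(x_0,P_0)$
is centered, with
\[
h(x_0,P_0) \,<\, a \qquad \text{and} \qquad q(x_0) \,>\, T - r^2 \, ,
\]
then $z \cdot \Delta(x_0,P_0) = 0$.
\end{proposition}

\begin{proof}
Let $\PP$ be the set of all centered pairs $(x,P)$ such that
\[
h(x,P) \,\leq\, a+1 \qquad \text{and} \qquad q(x) \,\geq\, q(x_0) \, .
\]
For these pairs, \eqref{pythagoras} shows that $q>T$ on the boundary of $\Delta(x,P)$.
So $z \cdot \Delta(x,P)$ is defined, and the subset
\[
\PP' \,:=\, \{\, (x,P) \in \PP \,:\, z \cdot \Delta(x,P) \neq 0 \,\}
\]
is open and closed in $\PP$. If $(x,P) \in \PP'$, then $\Delta(x,P)$ meets $|z|$. Hence
$q(x) \leq T$, and by \eqref{compare} the point $x$ lies within $g$--distance $2\iota$
of $|z|$. Therefore $\PP'$ is compact.

Assume that $(x_0,P_0) \in \PP'$. Choose $(x,P) \in \PP'$ at which the function
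\[
\Phi \,:=\, q - \max(h-a \, , \, 0)
\]
attains its maximum on $\PP'$. Since $\Phi(x,P) \geq q(x_0) > T-1$ and $q(x) \leq T$, we
have $h(x,P) < a+1$. We will reach a contradiction in four steps.

\medskip
\noindent
\emph{Step 1: at every maximum point of $\Phi$ on $\PP'$, we have $h \geq a$.}

Suppose that $h(x,P)<a$. As $d \geq 1$, there is a unit vector $e \in P^\perp$ with
$\langle \dev(x), e\rangle \geq 0$. For small $s>0$, the pair $(x+se,P)$ is centered and
satisfies $h<a$ and $q(x+se)>q(x)$. It therefore lies in $\PP'$ and has a larger value
of $\Phi$, which is impossible.

\medskip
\noindent
\emph{Step 2: the metric $g_x$ has a bounded off--diagonal block.}

Write $|v|_x^2 = \langle Gv,v\rangle$ with $G$ symmetric. Let
$E : P \longrightarrow P^\perp$ be the restriction of $G$ to $P$ followed by the
orthogonal projection to $P^\perp$, and let $\|E\|$ be its Hilbert--Schmidt norm. We
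claim that $\|E\| \leq \beta$.

Let $\Omega$ be the skew--symmetric endomorphism of $\RR^n$ equal to $-E$ on $P$ and to
$E^\ast$ on $P^\perp$. For small $s$, let $x_s$ be the point near $x$ with
$\dev(x_s) = \exp(s\Omega)\dev(x)$, and let $P_s := \exp(s\Omega)P$. The pairs
$(x_s,P_s)$ are centered, and $q(x_s) = q(x)$. The velocity of $x_s$ at $s=0$ is
\[
\xi \,=\, E^\ast \dev(x) \,\in\, P \, .
\]
Since $\xi$ lies in $P$ and $q(x) \leq R$, we have
$|\xi|_x \leq \sqrt{a+1}\,\|E\|\sqrt{R}$. Using \eqref{derivative}, we obtain
\[
\begin{split}
\frac{d}{ds}\Big|_{s=0} h(x_s,P_s)
&\,=\, 2\sum_j \langle Gp_j, \Omega p_j\rangle + \sum_j (D_\xi g)(p_j,p_j) \\
&\,\leq\, -2\|E\|^2 + \beta\,\|E\| \, .
\end{split}
\]
If $\|E\|>\beta$, this derivative is negative. Then for small $s>0$, the pair
$(x_s,P_s)$ lies in $\PP'$ and has the same value of $q$ and a smaller value of $h$. If
$h(x,P)>a$, this increases $\Phi$. If $h(x,P)=a$, it gives a maximum point of $\Phi$
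with $h<a$, contrary to Step 1. The claim follows.

\medskip
\noindent
\emph{Step 3: there is a Euclidean unit vector $e \in P^\perp$ with
$|e|_x^2 \leq \Lambda$.}

Suppose not. Then $|w|_x^2 \geq \Lambda |w|^2$ for all $w \in P^\perp$. Let $P'$ be the
subspace provided by Lemma \ref{long} at $x$. Since $\Lambda>c$, we have
$P' \cap P^\perp = 0$, so $P'$ is a graph over $P$. Given $p \in P$, choose
$w \in P^\perp$ with $p+w \in P'$. Then
\[
c\,(|p|^2+|w|^2) \,\geq\, |p+w|_x^2 \,\geq\,
|p|_x^2 - 2\beta\,|p|\,|w| + \Lambda\,|w|^2
\]
by Step 2. Consequently,
\[
|p|_x^2 \,\leq\, c\,|p|^2 + \frac{\beta^2}{\Lambda-c}\,|p|^2 \,\leq\, (c+1)\,|p|^2 \, .
\]
This gives $h(x,P) \leq k(c+1) < a$, contrary to Step 1.

\medskip
\noindent
\emph{Step 4: the intersection number $z \cdot \Delta(x,P)$ vanishes.}

Take $e$ as in Step 3, with its sign chosen so that
$\langle \dev(x),e\rangle \geq 0$. For $v \in P$ and $s \geq 0$ with
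$|v|^2+s^2 \leq r^2$, we have
\[
|v+se|_x \,\leq\, \sqrt{a+1}\,|v| + \sqrt{\Lambda}\,s
\,\leq\, r\sqrt{a+1+\Lambda} \,\leq\, \iota \, .
\]
So the points $x+v+se$ are defined, and they form a half--ball of dimension $k+1$ in
$X$. Its boundary is the union of $\Delta(x,P)$ and a hemisphere. On the hemisphere,
\[
q \,=\, q(x) + 2s\,\langle \dev(x),e\rangle + r^2 \,>\, T \, .
\]
Thus the hemisphere misses $|z|$, and $z \cdot \Delta(x,P) = 0$. This contradicts the
fact that $(x,P) \in \PP'$.
\end{proof}

\section{The vanishing theorem}

The proof of the vanishing theorem consists in moving a cycle into smaller and smaller
sublevel sets of $q$. Since $q$ need not be proper, we cannot apply Morse theory to it
directly. Also, Proposition \ref{discs} applies only to discs near the top level of
the cycle. The function $\tau$ in the next proof is proper, and its critical points in
the relevant range are confined to a thin shell.

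\begin{proposition}\label{descent}
For every $R_0>0$ there is a number $\delta>0$ with the following property. If
$t \leq R_0$ and $i \geq d$, then every $i$--cycle with coefficients in $A$ supported in
$\{q \leq t\}$ is homologous in $X$ to a cycle supported in $\{q \leq t-\delta\}$.
\end{proposition}

\begin{proof}
Take the constants in \eqref{constants} for $R := R_0+1$, and put
\[
\delta \,:=\, r^2/20 \, , \qquad T \,:=\, t+5\delta \,\leq\, R \, .
\]
Let $z$ be an $i$--cycle supported in $\{q \leq t\}$.

\medskip
\noindent
\emph{Step 1: the Morse function.}

Let $u$ be the function in Lemma \ref{exhaustion}. Fix a smooth function
$\chi : [0,\infty) \longrightarrow [0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on
$[1,\infty)$. Let $\varepsilon \in (0,1]$ be so small that $\varepsilon u \leq 1/2$ on
$|z|$. Two further smallness conditions on $\varepsilon$ are imposed in Step 2.

By Sard's theorem, the proper function $q+\delta\varepsilon u$ has a regular value $t_1$
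in the interval $(t-3\delta \, , \, t-2\delta)$. Put
\[
F \,:=\, q + \delta\varepsilon u - t_1 \, .
\]
There is a number $\kappa>0$ such that $dF$ does not vanish on the compact set
$\{|F| \leq \kappa\}$. Choose $\theta_1 \in (0,1/5]$ with
$5\delta\theta_1 \leq \kappa/2$, and define
\[
\theta \,:=\, \chi(\varepsilon u) + \theta_1 \, , \qquad
\tau \,:=\, \frac{F+\psi}{\theta} \, .
\]
Here $\psi$ is a smooth function with compact support, chosen so that
\begin{itemize}
\item $|\psi| \leq \min(\delta/2 \, , \, \kappa/2)$, and $d\psi$ and $D^2\psi$ have
$g$--norm at most $\varepsilon$,

\item $d(F+\psi)$ does not vanish on $\{|F| \leq \kappa\}$, and

\item the critical points of $\tau$ in $\{0 \leq \tau \leq 5\delta\}$ are nondegenerate
and have distinct critical values, different from $0$ and $5\delta$.
\end{itemize}
Such a function exists by the density of Morse functions. The function $\tau$ is proper
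and bounded below. Write $Y_\lambda := \{\tau \leq \lambda\}$.

On $|z|$ we have $F+\psi \leq 4\delta$ and $\theta \geq 1$. On $Y_{5\delta}$ we have
$F+\psi \leq 6\delta$, and on $Y_0$ we have $F+\psi \leq 0$. It follows that
\begin{equation}\label{levels}
|z| \,\subset\, Y_{5\delta} \,\subset\, \{q \leq T\} \qquad \text{and} \qquad
Y_0 \,\subset\, \{q \leq t-\delta\} \, .
\end{equation}
It therefore suffices to show that $H_i(Y_0;A) \longrightarrow H_i(Y_{5\delta};A)$ is
surjective.

\medskip
\noindent
\emph{Step 2: the critical points.}

Let $x$ be a critical point of $\tau$ with critical value $\lambda \in (0,5\delta)$.
Suppose that $\varepsilon u(x) \geq 1$. Then $\theta = \theta_1$ and $d\theta = 0$ at
$x$. Hence $d(F+\psi)$ vanishes at $x$, while
$|F(x)| \leq 5\delta\theta_1 + \kappa/2 \leq \kappa$. This was excluded, so
$\varepsilon u(x)<1$. Since $F+\psi \geq 0$ at $x$, we conclude that
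\begin{equation}\label{shell}
q(x) \,\geq\, t_1 - \delta - \delta/2 \,\geq\, t-5\delta \, .
\end{equation}

Consider the function
\[
f \,:=\, \theta\,(\tau-\lambda) \,=\, q + w \, , \qquad
w \,:=\, \delta\varepsilon u - t_1 + \psi - \lambda\theta \, .
\]
It vanishes at $x$ together with its differential, and $D^2f = \theta\, D^2\tau$ at $x$.
The $g$--norms of $dw$ and $D^2w$ are everywhere at most $C'\varepsilon$, where $C'$
depends only on $u$ and $\chi$. We require of $\varepsilon$ that
\begin{equation}\label{epsilon}
2cC'\varepsilon \,\leq\, 1 \qquad \text{and} \qquad
c\,(C'\varepsilon)^2 \,\leq\, \delta \, .
\end{equation}

Let $P$ be the subspace given by Lemma \ref{long} at $x$, and let
$\Delta := \Delta(x,P)$. By \eqref{compare}, we have $|v|_y^2 \leq 2c|v|^2$ for all
$y \in \Delta$ and $v \in P$. Hence along $\Delta$,
\[
D^2f(v,v) \,\geq\, 2|v|^2 - 2cC'\varepsilon\,|v|^2 \,\geq\, |v|^2 \qquad (v \in P) \, .
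\]
So $f$ is strictly convex on $\Delta$ and has a critical point at $x$. This has two
consequences. The Hessian of $\tau$ at $x$ is positive definite on $P$, so the index of
$x$ is at most $d$. Moreover,
\begin{equation}\label{touch}
\Delta \cap Y_\lambda \,=\, \{x\} \, .
\end{equation}

Next we show that
\begin{equation}\label{zero}
z' \cdot \Delta \,=\, 0 \qquad
\text{for every $d$--cycle $z'$ supported in } \{q \leq T\} \, .
\end{equation}
Let $v_0$ be the orthogonal projection of $\dev(x)$ to $P$. At $x$ we have $dq = -dw$,
and therefore
\[
2|v_0|^2 \,=\, dq(v_0) \,\leq\, C'\varepsilon\sqrt{c}\;|v_0| \, .
\]
By \eqref{epsilon}, this gives $|v_0|^2 \leq \delta$. The point $x' := x-v_0$ lies in
$\Delta$, and the pair $(x',P)$ is centered. Using \eqref{shell}, we get
\[
h(x',P) \,\leq\, 2kc \,<\, a \, , \qquad
q(x') \,=\, q(x)-|v_0|^2 \,\geq\, T-11\delta \,>\, T-r^2 \, .
\]
Thus $z' \cdot \Delta(x',P) = 0$ by Proposition \ref{discs}. Each of the discs $\Delta$
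and $\Delta(x',P)$ meets $\{q \leq T\}$ only within the flat disc of radius
$\sqrt{11\delta}$ about $x'$. This smaller disc lies in the interior of both, because
$\sqrt{11\delta}+\sqrt{\delta}<r$. So the two intersection numbers agree, and
\eqref{zero} follows.

\medskip
\noindent
\emph{Step 3: crossing a critical level.}

Let $x$ and $\lambda$ be as in Step 2. Choose $\lambda_- < \lambda < \lambda_+$ close
to $\lambda$. By \cite[Theorem 3.2]{Mi63}, the set $Y_{\lambda_+}$ deformation retracts
onto $Y_{\lambda_-} \cup e$, where $e$ is a cell through $x$ whose dimension is the
index of $x$. This cell is contained in $Y_\lambda$, and the Hessian of $\tau$ is
negative definite on $T_xe$.

If the index of $x$ is less than $i$, then
$H_i(Y_{\lambda_+},Y_{\lambda_-};A) = 0$. Since the index is at most $d$ and
$i \geq d$, the only other possibility is that both are equal to $d$. In that case
every class in $H_d(Y_{\lambda_+};A)$ is represented by a cycle
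\[
z' \,=\, m\,e + y \, ,
\]
where $m \in A$ and $y$ is a chain in $Y_{\lambda_-}$. By \eqref{touch}, this cycle
meets $\Delta$ at most at $x$. The cell $e$ is transverse to $\Delta$ there, because the
Hessian is negative definite on $T_xe$ and positive definite on $P$. Hence
$z' \cdot \Delta = \pm m$. By \eqref{levels} and \eqref{zero}, we have $m=0$.

In both cases, $H_i(Y_{\lambda_-};A) \longrightarrow H_i(Y_{\lambda_+};A)$ is
surjective. There are finitely many critical levels between $0$ and $5\delta$, so the
proof is complete.
\end{proof}

We now come to the main result.

\begin{theorem}\label{main}
Let $M$ be a compact connected affine manifold of discompactness at most $d$, where
$d \geq 1$. Let $X$ be a connected cover of the holonomy cover of $M$. Then
$H_i(X;A) = 0$ for all $i \geq d$ and all abelian groups $A$.
\end{theorem}

\begin{proof}
The manifold $X$ is not compact, because $\dev$ is an open map to $\RR^n$. This settles
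the case $d \geq n$. Let $d \leq n-1$, and let $z$ be an $i$--cycle with $i \geq d$. Its
support lies in $\{q \leq R_0\}$ for some $R_0>0$. Applying Proposition \ref{descent}
repeatedly, with the same $\delta$, we see that $z$ is homologous to a cycle supported
in $\{q \leq R_0-j\delta\}$ for every $j \geq 1$. For large $j$ this set is empty.
\end{proof}

\begin{corollary}\label{aspherical}
A compact connected affine manifold $M$ of discompactness at most two is aspherical. If
its dimension $n$ is at least five, then its universal cover is diffeomorphic to
$\RR^n$.
\end{corollary}

\begin{proof}
Let $X$ be the universal cover. It is simply connected, and $H_i(X;\ZZ) = 0$ for
$i \geq 2$ by Theorem \ref{main}. So $X$ is contractible.

Now let $n \geq 5$. By Lemmas \ref{exhaustion} and \ref{long}, for small
$\varepsilon>0$ the Hessian of the proper function $q+\varepsilon u$ is positive
definite on a subspace of codimension two at every point. After a small perturbation,
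we get a proper Morse function $f$, bounded below, all of whose critical points have
index at most two. If $t$ is a regular value, then up to homotopy $X$ is obtained from
$\{f \geq t\}$ by attaching finitely many cells of dimension at least $n-2 \geq 3$.
Hence $\{f \geq t\}$ is connected and simply connected. So $X$ is simply connected at
infinity. A contractible smooth manifold of dimension at least five with this property
is diffeomorphic to $\RR^n$ by \cite{St62}.
\end{proof}

\begin{corollary}\label{complete}
Let $M$ be a compact connected affine manifold.
\begin{enumerate}
\item[(i)] If $M$ is special, has discompactness at most two, and $\pi_1(M)$ is
virtually solvable, then $M$ is complete.

\item[(ii)] If $M$ is a flat symplectic four--manifold, or a flat pseudo--Riemannian
manifold of signature $(p,2)$ with $p \geq 2$, then $M$ is complete if and only if
$\pi_1(M)$ is virtually solvable.
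\end{enumerate}
\end{corollary}

\begin{proof}
Completeness is unaffected by passing to a finite cover. For (i), we may therefore
assume that $\pi_1(M)$ is solvable. By Corollary \ref{aspherical}, it is a Poincar\'e
duality group. Solvable Poincar\'e duality groups are polycyclic \cite{Bi72}, and a
polycyclic group has a subgroup of finite index which is a lattice in a simply
connected solvable Lie group \cite[Theorem 4.28]{Ra72}. So a finite cover of $M$ is
homotopy equivalent to a compact solvmanifold. Goldman and Hirsch \cite{GH86} proved
that a compact special affine manifold with the homotopy type of a solvmanifold is
complete.

In (ii), the discompactness is at most two, and an orientable cover of degree at most
two is special. So one implication follows from (i). The converse is the Auslander
conjecture for these manifolds. It asserts that a group acting properly and
cocompactly on $\RR^n$ by affine maps is virtually solvable. This is known for $n=4$
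(see \cite{To16}) and for groups preserving a form of signature $(n-2,2)$
\cite{AMS05}.
\end{proof}

Theorem \ref{intro-two} follows from these two corollaries. Finally, we turn to larger
values of $d$.

\begin{corollary}\label{prime}
Let $M$ be a compact connected affine manifold of dimension $n \geq 3$.
\begin{enumerate}
\item[(i)] If the discompactness of $M$ is at most $n-1$, then $\pi_1(M)$ has one end.
In particular, $M$ is not a connected sum of two manifolds with nontrivial fundamental
groups. This applies if $M$ is special, and also if $b_1(M) = 0$.

\item[(ii)] If the discompactness of $M$ is at most $(n+1)/2$ and $M = M_1 \# M_2$, then
$M_1$ or $M_2$ is a homotopy sphere. This applies if $M$ is flat symplectic or flat
pseudo--Riemannian.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $X$ be the universal cover. In (i), Theorem \ref{main} and Poincar\'e duality give
\[
H^1_c(X;\ZZ/2) \,\cong\, H_{n-1}(X;\ZZ/2) \,=\, 0 \, .
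\]
As $X$ is not compact, it has exactly one end, and so does $\pi_1(M)$. A free product of
two nontrivial groups has more than one end. If $M$ is special or $b_1(M) = 0$, then
the linear holonomy has determinant $\pm 1$, so the discompactness is at most $n-1$.

In (ii), put $d := \lfloor (n+1)/2 \rfloor \leq n-1$. By (i), we may assume that $M_2$
is simply connected. Then $X$ is a connected sum of $M_2$ with a noncompact manifold.
So for every field $K$ and $0<i<n$, the group $H_i(M_2;K)$ injects into $H_i(X;K)$, and
it vanishes for $i \geq d$ by Theorem \ref{main}. If $0<i<d$, then $n-i \geq d$, so it
vanishes by Poincar\'e duality. Thus $M_2$ is a simply connected homology sphere, and
hence a homotopy sphere.
\end{proof}

\end{document}
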